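\documentclass[reqno]{amsart}
\usepackage[margin=1.15in]{geometry}
\usepackage{amssymb,mathtools}

\newcommand{\CN}{\mathcal N}\newcommand{\CO}{\mathcal O}\newcommand{\CZ}{\mathcal Z}
\newcommand{\CT}{\mathcal T}\newcommand{\CH}{\mathcal H}\newcommand{\CB}{\mathcal B}
\newcommand{\CY}{\mathcal Y}\newcommand{\CX}{\mathcal X}\newcommand{\CV}{\mathcal V}
\newcommand{\CF}{\mathcal F}\newcommand{\CL}{\mathcal L}\newcommand{\CS}{\mathcal S}
\newcommand{\CA}{\mathcal A}\newcommand{\BV}{\mathbb V}\newcommand{\BL}{\mathbb L}
\newcommand{\BZ}{\mathbb Z}\newcommand{\BQ}{\mathbb Q}
\newcommand{\fp}{\mathfrak p}\newcommand{\fq}{\mathfrak q}
\newcommand{\Eb}{\overline{\mathcal E}}
\newcommand{\ov}{\overline}\newcommand{\wt}{\widetilde}\newcommand{\wh}{\widehat}
\newcommand{\GL}{\mathrm{GL}}\newcommand{\SL}{\mathrm{SL}}\newcommand{\U}{\mathrm U}
\newcommand{\red}{\mathrm{red}}\newcommand{\rig}{\mathrm{rig}}
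\DeclareMathOperator{\Orb}{Orb}\DeclareMathOperator{\Int}{Int}\DeclareMathOperator{\BC}{BC}
\DeclareMathOperator{\Lie}{Lie}\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}\DeclareMathOperator{\val}{val}\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Spf}{Spf}\DeclareMathOperator{\Spec}{Spec}
\newcommand{\del}{\operatorname{\partial Orb}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\begin{document}

\title[Arithmetic transfer for Hecke correspondences]{Arithmetic transfer for Hecke correspondences on exotic smooth formal moduli spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $F/F_0$ be a ramified quadratic extension of $p$-adic fields, with $p$ odd, and let $n\geq3$ be odd. We prove an arithmetic transfer identity on the exotic smooth Rapoport--Zink space for $\U(n-1)\times\U(n)$, for every element of the spherical Hecke algebra of $\U(n-1)$. The test functions are explicit, they are compatible with base change, and there is no correction term. For the unit element this is the identity conjectured by Rapoport, Smithling and Zhang, and proved by them for $n=3$. The proof uses no Shimura varieties and no induction on $n$.
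\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The arithmetic Gan--Gross--Prasad conjecture \cite{GGP} extends the Gross--Zagier formula to diagonal cycles on Shimura varieties of higher dimension. In W.~Zhang's approach to it \cite{Z12}, each non-split finite place calls for an identity between an intersection number on a Rapoport--Zink space and the derivative of an orbital integral. At unramified places this is the arithmetic fundamental lemma, proved by global methods in \cite{Z21,MZ,ZZ}. Li, Rapoport and Zhang \cite{LRZ} conjectured that it extends to spherical Hecke functions, in analogy with Leslie's fundamental lemma \cite{Le}, and they proved this for $\U(1)\times\U(2)$.

At ramified places, Rapoport, Smithling and Zhang \cite{RSZ1} formulated an arithmetic transfer (AT) conjecture for $\U(n-1)\times\U(n)$ with $n$ odd, and proved it for $n=3$ over $\BQ_p$. Further ramified AT conjectures, with proofs in the lowest dimensions, are given in \cite{RSZ2,LuRZ}. In these conjectures the test function is only asserted to exist. We show here that the situation of \cite{RSZ1} has explicit test functions, and that the identity holds in every dimension for a whole Hecke algebra.

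\smallskip

Let $F/F_0$ be a ramified quadratic extension of $p$-adic fields, $p\ne2$, with uniformizers $\pi$ and $\varpi=\pi^2$ and residue field $k$ of order $q$. Let $\eta$ be the quadratic character of $F/F_0$, and let $\wt\eta$ be an extension to $F^\times$ which is trivial on $1+\pi O_F$. Let $n=2m+1\geq3$. Let $W_0^\flat$ and $W_1^\flat$ be the split and non-split hermitian spaces of dimension $2m$, and put $W_i=W_i^\flat\oplus Fe$ with $e$ of norm $1$. Fix a $\pi$-modular lattice $\Lambda_0\subset W_0^\flat$, and let $K^\flat$ and $K$ be the stabilizers of $\Lambda_0$ and $\Lambda_0\oplus O_Fe$. Put
\[
G'=\GL_{2m}(F)\times\GL_n(F),\qquad G_i=\U(W_i^\flat)\times\U(W_i),
\]
and $K'^\flat=\GL_{2m}(O_F)$, $K'=\GL_n(O_F)$. We use the notions of matching and transfer of \cite[\S2.1, \S5.1]{RSZ1}. Thus for regular semi-simple $\boldsymbol\gamma=(\gamma_1,\gamma_2)\in G'$,
\[
\Orb(\boldsymbol\gamma,f',s)=\int f'(h^{-1}\gamma_1h',h^{-1}\gamma_2h'')\,\lvert\det h\rvert_F^s\,\eta(\det h')\,dh\,dh'\,dh'',
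\]
with $h\in\GL_{2m}(F)$, $h'\in\GL_{2m}(F_0)$ and $h''\in\GL_n(F_0)$, and $\del$ is the derivative at $s=0$. The transfer factor is
\[
\omega(\boldsymbol\gamma)=\wt\eta\bigl(\det(\wt\gamma)^{-m}\det(\wt\gamma^ie)_{0\le i<n}\bigr),\qquad \wt\gamma=\gamma_1^{-1}\gamma_2\,\ov\gamma_2^{\,-1}\ov\gamma_1 .
\]
The group $K^\flat$ and the standard maximal compact subgroups of the general linear groups have volume $1$.

Let $\CH$ be the Hecke algebra of $(\U(W_0^\flat),K^\flat)$, and $\CH'$ that of $(\GL_{2m}(F),K'^\flat)$. The map $(\chi_i)_{i\le m}\mapsto(\chi_i^{\pm1})_{i\le m}$ on Satake parameters defines a surjective homomorphism $\BC\colon\CH'\to\CH$. Let $\gamma_0$ be the block diagonal matrix with $m$ blocks $\bigl[\begin{smallmatrix}0&-\pi\\ \pi^{-1}&0\end{smallmatrix}\bigr]$. Put $x_0=1+\gamma_0$ and $J=\GL_{2m}(F_0)\cap x_0^{-1}K'^\flat x_0$. For $\varphi\in\CH'$ we define
\begin{equation}\label{test}
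f'_\varphi(\gamma_1,\gamma_2):=\frac{\wt\eta(2\pi)^m}{\vol J}\;\varphi(\gamma_1x_0^{-1})\,\bigl(\mathbf 1_{K'}+\mathbf 1_{\pi K'}\bigr)(\gamma_2).
\end{equation}

On the geometric side, let $\delta\colon\CN_{n-1}\hookrightarrow\CN_n$ be the embedding of exotic smooth spaces of \cite[\S\S3--4]{RSZ1}, with graph $\Delta$. Each $f\in\CH$ gives a correspondence $\CT_f$ on $\CN_{n-1}$, the flat closure of the Hecke correspondence on the generic fiber (\S\ref{s:hecke}). For $\mathbf g\in G_1$ we put
\[
\Int(\mathbf g,f):=\chi\bigl(\CN_{n-1}\times\CN_n,\ (1\times\delta)_*\CO_{\CT_f}\otimes^\BL\CO_{\mathbf g\Delta}\bigr).
\]
For $f=\mathbf 1_{K^\flat}$ this is the number $\Int(\mathbf g)$ of \cite{RSZ1}.

\begin{theorem}\label{main}
Let $\varphi\in\CH'$ and $f=\BC(\varphi)$.
\begin{enumerate}
\item[(i)] The function $f'_\varphi$ transfers to $(f\otimes\mathbf 1_K,0)$.
\item[(ii)] Let $\boldsymbol\gamma\in G'$ match a regular semi-simple element $\mathbf g\in G_1$. Then the intersection defining $\Int(\mathbf g,f)$ is a proper scheme, and
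\[
\omega(\boldsymbol\gamma)\del(\boldsymbol\gamma,f'_\varphi)=-\Int(\mathbf g,f)\cdot\log q .
\]
\end{enumerate}
\end{theorem}

For $\varphi=\mathbf 1_{K'^\flat}$ we obtain \cite[Conj.~5.3(a)]{RSZ1} for all odd $n$ and all $F_0$, and hence also \cite[Conj.~1.1(a)]{RSZ1}. It is suggested in \cite[Rem.~5.4(iii)]{RSZ1} that the test function might be found in a pro-unipotent Hecke algebra. For the standard Iwahori subgroup this fails.

\begin{proposition}\label{prou}
No function which is right invariant under the pro-unipotent radical of the standard Iwahori subgroup of $G'$ transfers to $(\mathbf 1_{K^\flat\times K},0)$.
\end{proposition}

Here is an outline of the proof. As in \cite{Z21}, a Cayley transform turns both sides of (ii) into functions of a pair $(g,u)\in\U(W_1^\flat)\times W_1^\flat$. We show that the two sides satisfy the same inhomogeneous functional equation under the Fourier transform in $u$. For vertical curves, the geometric input is the local modularity of Li--Zhang \cite{LZ} and Li--Liu \cite{LL}. For horizontal curves, we compare a group of extensions, modeled on Artin's formal Brauer group \cite{Ar}, with a one-dimensional $p$-divisible group. Both sides are also unchanged when $g$ is multiplied by an integral transvection along $u$. A rigidity theorem then shows that a function with these two symmetries vanishes on the non-split space. The use of the Weil representation and of an uncertainty principle in this subject goes back to Beuzart-Plessis \cite{BP1} and to \cite{Z21,LZ}. Their induction on the dimension does not apply directly to Hecke functions, and the transvections take its place.

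Two questions are not settled here. We do not treat Hecke operators on the larger group $\U(W_0)$, because they destroy the invariance under transvections. Nor do we treat part (b) of the conjectures in \cite{RSZ1}, which concerns arbitrary test functions.

Part~1 introduces the objects and reduces the problem to pairs. Parts~2 and~3 prove the functional equations for the geometric and analytic sides, and Part~3 deduces the results above. Part~4 proves the rigidity theorem and depends only on \S\ref{s:setup}.

\subsection*{Notation}
We write $O=O_{F_0}$ and fix a character $\psi$ of $F_0$ of conductor $O$. We let $C$ be the completed algebraic closure of $\breve F$, with $\val(\pi)=1$. When $F_0\neq\BQ_p$, all $p$-divisible groups are strict $O$-modules, and polarizations and Dieudonn\'e theory are relative to $O$ \cite{ACZ}, as in \cite{LL,LuRZ}.

\part{The setting}

\section{Group-theoretic setup}\label{s:setup}

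\subsection{Pairs}
Let $V$ be $W_0^\flat$ or $W_1^\flat$. We denote by $(\ ,\ )$ its hermitian form divided by $-\varpi$, taken linear in the first variable, and we put $u^*=(\,\cdot\,,u)$. Dual lattices are taken with respect to $\tr_{F/F_0}(x,y)$. Thus ``$\pi$-modular'' now reads ``self-dual'', and $V$ has a self-dual $O_F$-lattice if and only if it is split. The Fourier transform is taken with respect to $\psi(\tr_{F/F_0}(x,y))$ and the self-dual measure.

A \emph{pair} is an element $(g,u)\in\U(V)\times V$ with $F[g]u=V$. We call $g$ \emph{regular} if its eigenvalues are distinct. In that case let $E=F[g]$, and let $E_0=\prod_jE_{0,j}$ be its subalgebra of self-adjoint elements, written as a product of fields. Correspondingly $E=\prod E_j$ and $V=\bigoplus V_j$. A superscript $j$ denotes the components other than the $j$-th. Define $\xi\colon V\to E_0$ by
\[
(bu,u)=\tr_{E_0/F_0}(b\,\xi(u)),\qquad b\in E_0 .
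\]
Then $(g,u)$ is a pair exactly when $u$ lies in $V^\times:=\xi^{-1}(E_0^\times)$. The pairs on the two spaces with the same characteristic polynomial as $g$ are classified up to isomorphism by $\xi\in E_0^\times$.

The Weil representation of $\SL_2(E_0)=\prod\SL_2(E_{0,j})$ acts on distributions on $V$, with the $j$-th factor acting in the variable $u_j$. The upper unipotent element $n(b)$ acts by multiplication by $\psi((bu,u))$. Up to scalars, the diagonal elements act by dilations and the Weyl element acts by the Fourier transform. We write $n^-(b)$ for the lower unipotent elements.

We call $j$ \emph{non-split} if $E_j$ is a field. Let $d'\xi_j$ be the Haar measure on $E_{0,j}$ for which $d'\xi_j/|\xi_j|$ gives $E_{0,j}^\times/\varpi^\BZ$ volume $1$. For a function $\Psi$ on $E_0^\times$ put
\begin{equation}\label{defA}
(\CA\Psi)(\xi)=\sum_{j\text{ non-split}}[E_j:F]\int_{E_{0,j}}\frac{\Psi(\xi'_j,\xi^j)}{|\xi'_j-\xi_j|}\,d'\xi'_j ,
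\end{equation}
where $|\cdot|$ is the normalized absolute value of $E_{0,j}$. We use this only when $\Psi$ vanishes near $\xi$.

\subsection{Transvections}
Let $(g,u)$ be a pair with $(u,u)\in O$. For $\nu\in O$ put
\[
r_{u,\nu}=\bigl(1+\tfrac12\pi\nu\,uu^*\bigr)\bigl(1-\tfrac12\pi\nu\,uu^*\bigr)^{-1}\in\U(V).
\]
We call $(gr_{u,\nu},u)$ the \emph{transvection of $(g,u)$ by $\nu$}. Let $P(t)=\det(t-g)$ and
\[
M(t)=\tfrac\pi2\bigl((t+g)(t-g)^{-1}u,u\bigr)=Q(t)/P(t).
\]
The polynomials $P$ and $Q$ are coprime. By the formulas for a perturbation of rank one, transvection by $\nu$ has the effect
\begin{equation}\label{pencil}
(P,Q)\longmapsto\bigl(1-\tfrac12\pi\nu(u,u)\bigr)^{-1}\bigl(P-\nu Q,\ Q-\tfrac14\nu\varpi(u,u)^2P\bigr).
\end{equation}
Since $M$ has finitely many critical values, $gr_{u,\nu}$ is regular for all but finitely many $\nu$.

The following theorem is proved in Part~4. Let $V_c$ be the $g$-stable orthogonal summand of $V$ belonging to the eigenvalues of absolute value $1$, and let $u_c$ be the component of $u$ in it. The complement of $V_c$ is split.

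\begin{theorem}[Rigidity]\label{rigid}
Let $D$ be a function on the pairs $(g,u)\in\U(V)\times V$ with $g$ regular. Assume the following.
\begin{enumerate}
\item[(R1)] For each $g$, the function $D(g,\cdot)$ is locally constant on $V^\times$ and locally integrable on $V$, and it equals its Fourier transform up to sign.
\item[(R2)] If $D(g,u)\ne0$, then $(u,u)\in O$, and $D(gr_{u,\nu},u)\ne0$ for all $\nu\in O$ with $gr_{u,\nu}$ regular.
\item[(R3)] The characteristic polynomials of the elements $g$ with $D(g,\cdot)\neq0$ form a bounded set.
\end{enumerate}
If $D\ne0$, then $D(g,u)\ne0$ for some pair such that $O_F[g]u_c$ is a self-dual lattice in $V_c$. In particular, $D=0$ if $V$ is non-split.
\end{theorem}

\subsection{Orbital integrals}
We view $f\in\CH$ as a symmetric function of two self-dual lattices and put
\[
\Orb(g,u;f)=\sum_{\Lambda=\Lambda^\vee\ni u}f(\Lambda,g\Lambda).
\]
This is zero if $V$ is non-split. Let $S=\{\gamma\in\GL_{2m}(F)\mid\gamma\ov\gamma=1\}$, and define $\Phi_\varphi\in C_c^\infty(S)$ by
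\[
\Phi_\varphi(x\ov x^{-1})=\frac{\wt\eta(2\pi)^m}{\wt\eta(\det x)\vol J}\int_{\GL_{2m}(F_0)}\varphi(xhx_0^{-1})\,\eta(\det h)\,dh .
\]
Then
\begin{equation}\label{equiv}
\Phi_\varphi(\kappa\gamma\ov\kappa^{-1})=\wt\eta(\det\kappa)^{-1}\Phi_\varphi(\gamma),\qquad\kappa\in K'^\flat .
\end{equation}
Every pair $(g,u)$ \emph{matches} a triple $(\gamma,v,v^*)$, with $\gamma\in S$, $v$ a column vector over $F_0$ and $v^*$ a row vector over $F_0$. This means that some isomorphism $V\simeq F^{2m}$ carries $(g,u,u^*)$ to $(\gamma,v,v^*)$. The triple is unique up to $\GL_{2m}(F_0)$ \cite[\S2]{Z21}. Put $\omega(\gamma,v)=\wt\eta(\det(\gamma^iv)_{-m<i\le m})$ and
\[
O_\varphi(g,u;s)=\omega(\gamma,v)\int\Phi_\varphi(h^{-1}\gamma h)\,\eta(\det h)\,\lvert\det h\rvert_{F_0}^s\,dh ,
\]
where $h\in\GL_{2m}(F_0)$ runs over the elements with $h^{-1}v$ and $v^*h$ integral. Changing the triple multiplies this by an integral power of $q^s$.

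\begin{lemma}\label{inv}
The quantities $\Orb(g,u;f)$ and $O_\varphi(g,u;s)$ vanish unless $(u,u)\in O$. They are unchanged by transvections, for a suitable choice of triples.
\end{lemma}

\begin{proof}
The vanishing is clear, and $r_{u,\nu}$ preserves every self-dual lattice containing $u$. For $O_\varphi$, put $\rho=1+\frac12\pi\nu vv^*$. The triple $(\rho\gamma\ov\rho^{-1},v,v^*)$ matches $(gr_{u,\nu},u)$. On the domain of integration $h^{-1}\rho h\equiv1\bmod\pi$, so the integrand is unchanged by \eqref{equiv}. The determinant in $\omega(\gamma,v)$ is multiplied by powers of $\det\rho$ and $\det\ov\rho$, which lie in $1+\pi O_F$.
\end{proof}

\section{Hecke correspondences and intersection numbers}\label{s:hecke}

Write $\CN=\CN_{2m}$. It parametrizes framed triples $(X,\iota,\lambda)$ of signature $(1,2m-1)$ with $\ker\lambda=X[\iota(\pi)]$. The wedge and spin conditions say that
\[
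\CL:=(\iota(\pi)+\pi)\Lie X
\]
is locally a direct summand of rank one. The space $\CN$ is formally smooth of relative dimension $2m-1$ and essentially proper over $O_{\breve F}$ \cite[Prop.~3.8]{RSZ1}. Let $\Eb$ be the canonical lifting with the conjugate action, so that $\delta(X)=X\times\Eb$. We identify $W_1^\flat$ with the space $\BV$ of $O_F$-linear quasi-homomorphisms from $\Eb_{\ov k}$ to the framing object.

For $0\neq u\in\BV$, the locus $\CZ(u)$ where $u$ lifts to a homomorphism is a Cartier divisor, possibly empty \cite[\S2.4]{LL}. Since $\lambda$ is divisible by $\pi$, the quasi-homomorphism $\pi u^*$ lifts over $\CZ(u)$. Hence $\CZ(u)$ is empty unless $(u,u)\in O$, and $r_{u,\nu}$ lifts to an automorphism of $X$ over $\CZ(u)$.

For $z\in\CN(O_C)$, the module $\Lambda_z=\Hom_{O_F}(T\Eb,TX)$ is a self-dual lattice in a hermitian space $V_z$. Let $\mu$ be a double coset of $K^\flat$. Over an affine open $\Spf R\subset\CN$, the universal group $X$ extends to $\Spec R$. The self-dual lattices in position $\mu$ relative to its Tate lattice form a finite \'etale $R[1/p]$-scheme. For large $a$, this scheme embeds in the projective $R$-scheme of finite flat subgroups of $X[\pi^{2a}]$, and we take its closure there. Over the closure, the quotient of $X$ carries a polarization and satisfies the Kottwitz and wedge conditions, by flatness. It satisfies the spin condition by \cite[Lem.~3.3]{RSZ1}. Completing and gluing, we obtain a closed formal subscheme
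\[
\CT_\mu\subset\CN\times\CN .
\]
It is stable under $\U(\BV)$, and its local rings have dimension at most $2m$. We put $\CO_{\CT_f}=\sum_\mu f(\mu)[\CO_{\CT_\mu}]$, and for a pair on $\BV$,
\[
\Int(g,u;f)=\chi\bigl(\CN\times\CN,\ \CO_{\CT_f}\otimes^\BL(g,1)_*\CO_{\CZ(u)}\bigr).
\]
Since $r_{u,\nu}$ acts trivially on $\CZ(u)$, the intersection does not change under transvection, and
\begin{equation}\label{geominv}
\Int(gr_{u,\nu},u;f)=\Int(g,u;f).
\end{equation}
We show in \S\ref{s:fixed} that the intersection is a proper scheme when $g$ is regular. By transvection, the same then holds for all pairs.

\section{Reduction to pairs}

Let $(g,u)$ be a pair with $(u,u)\in O$ which matches $(\gamma,v,v^*)$, and let $w\in O$. Write $\gamma=\gamma_1\ov\gamma_1^{\,-1}$ and put
\[
Z=\begin{bmatrix}0&u\\ \varpi u^*&\pi w\end{bmatrix},\quad Y=\begin{bmatrix}0&v\\ v^*&w\end{bmatrix},\quad
\mathbf g=\Bigl(g,\frac{1+Z}{1-Z}\Bigr),\quad \boldsymbol\gamma=(\gamma_1,1+\pi Y).
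\]
Since $(g,Z)$ is conjugate to $(\gamma,\pi Y)$ under $\GL_{2m}(F)$, the elements $\mathbf g$ and $\boldsymbol\gamma$ match.

\begin{lemma}\label{cayley}
We have
\[
\Orb(\mathbf g,f\otimes\mathbf 1_K)=\Orb(g,u;f),\qquad\omega(\boldsymbol\gamma)\Orb(\boldsymbol\gamma,f'_\varphi,s)=O_\varphi(g,u;2s),
\]
and, on the non-split space, $\Int(\mathbf g,f)=\Int(g,u;f)$. The three left-hand sides are unchanged when the second components of $\mathbf g$ and $\boldsymbol\gamma$ are multiplied by $-1$ and $\pi$ respectively. They vanish on all regular semi-simple orbits not obtained in one of these two ways.
\end{lemma}

\begin{proof}
For a block matrix $y=\bigl[\begin{smallmatrix}a&b\\ c&d\end{smallmatrix}\bigr]$ with $d\ne-1$, put $y^\flat=a-b(1+d)^{-1}c$. If $y$ is unitary, so is $y^\flat$. By the Schur complement formula, $y^\flat=1$ if and only if $y=(1+Z)(1-Z)^{-1}$ for some $Z$ whose upper left block is zero.

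The lower right entry $d$ of $g_2$ is an invariant of the orbit of $(g_1,g_2)$, and it equals the lower right entry of $\wt\gamma$ for a matching element. If $g_2$ carries some $\Lambda\oplus O_Fe$ to some $\Lambda'\oplus O_Fe$, or some $X\times\Eb$ to some $X'\times\Eb$, then $d\in O_F$ and $1-d\ov d=-\varpi(b,b)\in\varpi O$. Moreover, $x\in\GL_n(F)$ lies in $K'\GL_n(F_0)$, resp.\ in $\pi K'\GL_n(F_0)$, exactly when $x\ov x^{-1}\equiv1$, resp.\ $-1$, modulo $\pi$. So all three quantities vanish unless $d\equiv\pm1\bmod\pi$. The stated symmetry is immediate and changes the sign of $d$.

Suppose that $d\equiv1$. After a translation we have $g_2^\flat=1$, and then $g_2$ has the displayed form with $2/(1+d)=1-\pi w-\varpi(u,u)$. This forces $w,(u,u)\in O$. It remains to prove the three formulas.

Suppose that $g_2$ lifts to an isomorphism $X\times\Eb\to X'\times\Eb$. Then $g_2^\flat=1$ and $b=(1+d)u$ lift, so $X=X'$ is a point of $\CZ(u)$. Conversely, $1\pm Z$ lift to automorphisms over $\CZ(u)$. Hence $(1\times\delta)^{-1}(\mathbf g\Delta)=(g,1)\CZ(u)$. This has codimension $2m$, as does the regularly embedded $\mathbf g\Delta$, so there are no higher Tor terms. The projection formula gives the identity for $\Int$. The same argument with lattices gives the first identity.

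Put $y=(1+\pi Y)(1-\pi Y)^{-1}$. If $h\in\GL_{2m}(F)$ satisfies $h^{-1}y\ov h\equiv1\bmod\pi$, then $h^{-1}\ov h=(h^{-1}y\ov h)^\flat\equiv1$, so $h\in\GL_{2m}(F_0)K'^\flat$. For $h\in\GL_{2m}(F_0)$, the congruence says that $h^{-1}v$ and $v^*h$ are integral. Therefore
\[
\Orb(\boldsymbol\gamma,f'_\varphi,s)=\wt\eta(\det\gamma_1)\,\omega(\gamma,v)^{-1}O_\varphi(g,u;2s).
\]
Finally $\wt\gamma=\gamma_1^{-1}(y\gamma^{-1})\gamma_1$, where $y^\flat=1$ and the upper right block of $y$ is $b=\pi(1+d)v$. Column operations give
\[
\det\gamma_1\cdot\det(\wt\gamma^ie)_{0\le i<n}=\det(\gamma^{-i}b)_{0\le i<2m}=(-\varpi)^m(1+d)^{2m}\det(\gamma)^{-m}\det(\gamma^iv)_{-m<i\le m}.
\]
This shows that the two notions of regular semi-simplicity agree. Since $-\varpi$ is a norm and $d\equiv\det y\equiv1\bmod\pi$, it also gives $\omega(\boldsymbol\gamma)=\wt\eta(\det\gamma_1)^{-1}\omega(\gamma,v)$.
\end{proof}

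\part{Geometric side}

In this part $g\in\U(\BV)$ is regular. We regard $\Orb(\,\cdot\,;f)$ as a function on $E_0^\times$; it vanishes on $\xi(\BV^\times)$. Our aim is the following functional equation.

\begin{theorem}\label{geomFE}
The function $I(u)=\Int(g,u;f)$ is locally constant on $\BV^\times$ and locally integrable on $\BV$, and
\[
I+\wh I=2\,\bigl(\CA\Orb(\,\cdot\,;f)\bigr)\circ\xi .
\]
\end{theorem}

\section{CM points}

Let $\CX$ be the Fargues--Fontaine curve of $C^\flat$ and $F_0$, with its point $\infty$. For a finite extension $E'/F_0$, the points $\infty_\tau$ of $\CX_{E'}$ above $\infty$ correspond to the embeddings $\tau\colon E'\to C$, and a line bundle on $\CX_{E'}$ is trivial if and only if it has degree zero \cite{FF}. We use the following facts from \cite[Thms.~A and B, \S5]{SW}.
\begin{itemize}
\item The $p$-divisible groups $X$ over $O_C$ are equivalent to the modifications $T\otimes\CO\subset\CF\subset T\otimes\CO(\infty)$, with $T=TX$.
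\item The bundle $\CF=\CF(X)$ is a fully faithful functor of $X\bmod p$ up to isogeny.
\item $H^0(\CF)$ is the universal cover $\wt X(O_C)$, and $X(O_C)=\wt X(O_C)/T$. The map to $\CF/(T\otimes\CO)=\Lie X\otimes C$ is the logarithm.
\end{itemize}
We write elements of $\wt X(O_C)$ as sequences $y=(y_0,y_1,\dots)$ with $\varpi y_{i+1}=y_i$.

Fix a generator $t$ of $T\Eb$. Let $\infty_1,\infty_2\in\CX_F$ correspond to the inclusion $F\subset C$ and to its conjugate. Then $\CF(\Eb)=\CO(\infty_2)\,t$. For $z\in\CN(O_C)$, the framing gives $\CF(X)=\CV(\infty_2)$ with $\CV=\BV\otimes_F\CO\,t$. The Tate module gives a trivial subbundle $\CV_z=V_z\otimes_F\CO\,t$. The hermitian bundles $\CV$ and $\CV_z$ agree away from $\infty_1$ and $\infty_2$. By the signature condition, $\CV_z$ has colength one in $\CV$ at $\infty_1$, and it is the dual modification at $\infty_2$. The resulting hyperplane in $\BV\otimes_FC$ is the \emph{period} of $z$.

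Conversely, suppose that a hyperplane gives a trivial modification $\CV'$. Then every self-dual lattice in $H^0(\CV')$ defines a point of $\CN(O_C)$, the spin condition again holding by \cite[Lem.~3.3]{RSZ1}.

Let $G$ be the one-dimensional $p$-divisible group given by $TX\otimes\CO\subset\CV+\CV_z$. The map $G\to X$ identifies $G^\rig$ with the closed subgroup $\log^{-1}(\CL\otimes C)$ of $X^\rig$; compare \cite{Fa}. It contains $u(t)_0$ for every $u\in\BV$. On the open disc $G^{\circ,\rig}$, let $\val$ denote the valuation of a coordinate. We put
\[
a_z(u)=\val\bigl(u(t)_0\bigr)\ \text{ if }u(t)_0\in G^\circ(O_C),\qquad a_z(u)=0\ \text{ otherwise}.
\]
For non-split $j$, let $V'_j$ be the hermitian line over $E_j$ which is not isometric to $\BV_j$.

\begin{proposition}\label{CM}
The points $z\in\CN(O_C)$ whose period is fixed by $g$ correspond to triples $(j,\tau,\Lambda_z)$, where $j$ is non-split, $\tau\colon E_j\to C$ is an $F$-embedding, and $\Lambda_z$ is a self-dual lattice in $V_z=V'_j\oplus\BV^j$. For such a point,
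\begin{equation}\label{az}
a_z(u)=\int_{V'_j}\frac{\mathbf 1_{\Lambda_z}(x+u^j)}{|\xi(x)-\xi(u_j)|}\,d'x ,
\end{equation}
where $d'x$ is the Haar measure whose image under $\xi$ is $2\,d'\xi_j$ on $\xi(V'_j)$. Moreover $\wh a_z=a_z$.
\end{proposition}

\begin{proof}
A $g$-stable hyperplane corresponds to an $F$-homomorphism $\tau\colon E\to C$. The associated modification is the line bundle $\CV(\infty_{\ov\tau}-\infty_\tau)$ on $\CX_E$, where $\ov\tau$ is $\tau$ composed with the involution. It is trivial exactly when $\tau$ and $\ov\tau$ factor through the same field, that is, through $E_j$ for a non-split $j$. Then $V_z=V_{z,j}\oplus\BV^j$, and
\[
\CF(G^\circ)=\CV_{z,j}(\infty_\tau)=\CV_j(\infty_{\ov\tau}).
\]

Choose non-zero vectors $x_1\in V_{z,j}$ and $u_1\in\BV_j$. Then $u_1=hx_1$ for a rational function $h$ on $\CX_{E_j}$, and $h\ov h=\epsilon:=\xi(u_1)/\xi(x_1)$. The rule $\phi x_1\mapsto\ov\phi u_1$ defines a conjugate-linear automorphism $\mathsf j$ of $\CF(G^\circ)$ with $\mathsf j^2=\epsilon$. So the quaternion algebra $E_j\oplus E_j\mathsf j$ acts on $\CF(G^\circ)$. This bundle has degree one on $\CX$, hence the algebra is not split. Thus $\epsilon$ is not a norm, and $V_{z,j}\simeq V'_j$.

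For $y\in\wt G^\circ(O_C)$ put $\val^\flat(y)=\lim_iq^{i[E_j:F_0]}\val(y_i)$. The Weierstrass factorization of $[\varpi^i]$ shows that $\val(y_0)$ is the average of $\val^\flat(y-x)$ over $x\in TG^\circ$. An isogeny of $G^\circ$ modulo $p$ is a power series whose Weierstrass degree is its degree, so it multiplies $\val^\flat$ by that degree. On our quaternion algebra the degree is $|\mathrm{Nrd}|^{-1}$, as one checks on the center. Since $\mathrm{Nrd}(a+b\mathsf j)\,\xi(x_1)=\xi(ax_1)-\xi(bu_1)$, we get
\[
\val^\flat(u_j-x)=\text{const}\cdot|\xi(x)-\xi(u_j)|^{-1},\qquad x\in V'_j,\quad u_j\in\BV_j .
\]
Now $u(t)_0$ lies in $G^\circ$ if and only if $x+u^j\in\Lambda_z$ for some $x\in V'_j$. These $x$ form a coset of $TG^\circ$, and $u(t)_0=(u_j-x)_0$. This proves \eqref{az} for some Haar measure $d'x$. For small $u\in\BV_j$ we have $a_z(\varpi u)-a_z(u)=\val(\varpi)=2$. By \eqref{az}, this difference is the volume of $(V'_j\smallsetminus0)/\varpi^\BZ$ for $d'x/|\xi(x)|$. This gives the stated normalization.

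The form $\xi(x)-\xi(u_j)$ is anisotropic of rank four over $E_{0,j}$. So the kernel $|\xi(x)-\xi(u_j)|^{-1}$ is a positive multiple of $\sum_{i\in\BZ}q_j^i\mathbf 1_{\mathfrak P^i}$. Here $q_j$ is the order of the residue field of $E_{0,j}$, and the balls $\mathfrak P^i$ form a self-dual chain with successive indices $q_j^2$. The Fourier transform of this sum is a positive multiple of the sum, and hence equal to it. Since $\mathbf 1_{\Lambda_z}$ is also its own Fourier transform, \eqref{az} gives $\wh a_z=a_z$.
\end{proof}

\section{The functional equation at a CM point}

Let $z=(j,\tau,\Lambda_z)$ be as in Proposition~\ref{CM}. As the period map is \'etale \cite[Prop.~5.17]{RZ}, the point $z$ is defined over the ring of integers $O'$ of a finite extension of $\breve F$. Let $\phi_z(u)$ be the valuation at $z$ of a local equation of $\CZ(u)$. The function $\phi_z$ is supported on the lattice
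\[
\Lambda=\Hom_{O_F}(\Eb_{\ov k},X_{\ov k})\subset\BV .
\]
We have $\Lambda\subset\Lambda^\vee$, and the inclusion is strict because $\BV$ is non-split.

For a scheme over $\Spf O'$, consider the $O_F$-linear extensions $0\to X\to Y\to\Eb\to0$ with $(\iota(\pi)+\pi)\Lie Y=\CL$, equipped with an $O_F$-linear quasi-splitting $\varsigma\colon\Eb\to Y$. Their isomorphism classes form a group functor $\CB$ under Baer sum. It is represented by a locally closed formal subscheme of the Rapoport--Zink space of $X\times\Eb$ \cite[Thm.~2.16]{RZ}. Each $u\in\BV$ gives a section $b(u)\in\CB(O')$, namely $Y=X\times\Eb$ with $\varsigma=(u,1)$. The locus where $b(u)=0$ is the locus where $u$ lifts.

\begin{lemma}\label{brauer}
The formal group scheme $\CB$ is $\pi$-adic and smooth of relative dimension one. Its identity component $\CB^0$ contains $b(u)$ for all $u\in\Lambda^\vee$.
\end{lemma}

\begin{proof}
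The crystal of $\Eb$ is free of rank one over $O_F\otimes\CO$, and its Hodge filtration is the image of $\iota(\pi)+\pi$. So the crystal of $Y$, evaluated on an affine square-zero thickening, splits as a module. In terms of a splitting, an $O_F$-stable Hodge filtration compatible with the extension is given by an element of $\Lie X$ killed by $\iota(\pi)-\pi$. The condition on $\Lie Y$ says that this element lies in $\CL$. By Grothendieck--Messing theory, $\CB$ is formally smooth of relative dimension one.

Identify the Dieudonn\'e module of $X_{\ov k}$ with a self-dual lattice $N\subset\BV\otimes_{F_0}\breve F_0$, and that of $\Eb_{\ov k}$ with $O_{\breve F}e_0$. Up to a unit, the Verschiebung is $\pi\sigma^{-1}$, where $\sigma$ is the Frobenius fixing $\BV$ and $e_0$. Put $\breve\Lambda=\Lambda\otimes O_{\breve F_0}$. Then $\bigcap_i\sigma^iN=\breve\Lambda$, and dually $\sum_i\sigma^iN=\breve\Lambda^\vee$. Consider the perfect group scheme
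\[
H=\{\,y\in\breve\Lambda^\vee/\breve\Lambda\mid\sigma y-y\in N/\breve\Lambda\,\}.
\]
For $y\in H$, the lattice $N+O_{\breve F}(e_0+y)$ is a Dieudonn\'e module in which $\pi(e_0+y)$ lies in the image of Verschiebung. It therefore defines a point of $\CB$. By Dieudonn\'e theory over perfect rings we get a morphism $H\to\CB$. It sends $u\in\Lambda^\vee/\Lambda$ to the reduction of $b(-u)$.

We claim that $H$ is connected. It is a Lang covering of the connected group $N/\breve\Lambda$, with kernel $\Lambda^\vee/\Lambda$. If it were disconnected, some non-zero $O$-linear map $\ell\colon\Lambda^\vee/\Lambda\to k$ would vanish on the part of the kernel lying in $H^0$. Extend $\ell$ linearly to $\breve\Lambda^\vee$. Its restriction to $H^0$ descends to a function $x$ on $N/\breve\Lambda$ with $x^q-x=\ell$. Since $\sum\sigma^iN=\breve\Lambda^\vee$, there is $y_1\in N$ with $\ell(y_1)=1$. On the Teichm\"uller line $a\mapsto[a]y_1$ we obtain a solution of $x^q-x=a$ in $\ov k[a^{1/p^\infty}]$, which is impossible. This proves the claim.

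So $b(\Lambda^\vee)\subset\CB^0$. As $\Lambda^\vee\neq\Lambda$, the group scheme $\CB_\red$ has positive dimension. The complete local rings of $\CB\otimes\ov k$ are power series rings in one variable. Hence $\CB\otimes\ov k=\CB_\red$.
\end{proof}

\begin{proposition}\label{horiz}
There is a constant $c$ with $\phi_z=\max(a_z-c,0)$, and $\phi_z+\wh\phi_z=a_z$.
\end{proposition}

\begin{proof}
Quasi-homomorphisms act on universal covers. Since $t_0=0$, the point $\varsigma(t)_0$ of $Y$ lies in $X$. This defines a homomorphism of formal schemes $\theta\colon\CB_{O_C}\to X$ with $\theta(b(u))=u(t)_0$.

At an $O_C$-point of $\CB$, the section $\varsigma(t)$ of $\CF(Y)$ vanishes at $\infty_2$, because $t$ does. Its logarithm therefore lies in $\CL\otimes C$, and $\theta$ maps $\CB^\rig$ into $G^\rig$. If $\varsigma(t)_0=0$, then $\varsigma$ maps $T\Eb$ into $TY$. It is then a morphism of modifications, and so a homomorphism. Thus $\theta$ is injective on $O_C$-points.

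The residue disc of $\CB$ at the origin is an open unit disc, which $\theta$ maps injectively to the open unit disc $G^{\circ,\rig}$. By the theory of Newton polygons, such a map adds a constant $c\geq0$ to valuations, and its image is $\{\val>c\}$. By the injectivity of $\theta$ on all of $\CB(O_C)$, the point $b(u)$ lies in the residue disc if and only if $a_z(u)>c$. This gives the first assertion.

The formal scheme $\CB^0$ is smooth of finite type with irreducible special fiber. So its generic fiber is connected and maps to $G^{\circ,\rig}$, and the coordinate of $G^\circ$ pulls back to a bounded function. After scaling this function to have supremum norm $1$, its reduction is non-zero, and therefore has a non-zero expansion at the origin. Hence its supremum equals its supremum on the residue disc. By Lemma~\ref{brauer}, $a_z\geq c$ on $\Lambda^\vee$.

By the ultrametric inequality, $\beta:=a_z-\phi_z=\min(a_z,c)$ is now invariant under translation by $\Lambda^\vee$. From $\wh a_z=a_z$ we obtain
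\[
\phi_z-\wh\beta=\wh\phi_z-\beta .
\]
The left side is supported on $\Lambda$, and the right side is invariant under $\Lambda^\vee\supsetneq\Lambda$. So both sides vanish, and $\wh\phi_z=\beta$.
\end{proof}

\section{The fixed point cycle}\label{s:fixed}

For a complete irreducible curve $\mathcal C\subset\CN_\red$, put $\phi_{\mathcal C}(u)=\deg\CO(\CZ(u))|_{\mathcal C}$.

\begin{proposition}[Li--Liu]\label{vert}
The function $\phi_{\mathcal C}$ extends to a Schwartz function on $\BV$, and $\wh\phi_{\mathcal C}=-\phi_{\mathcal C}$.
\end{proposition}

\begin{proof}
This is contained in \cite[\S2.3, \S2.6]{LL}. The scheme $\CN_\red$ is a locally finite union of smooth projective Bruhat--Tits strata, indexed by vertex lattices. The strata of type $4$ are curves, and the assertion is proved there for their connected components. It is also proved there that these components generate the $1$-cycles of every stratum up to $\ell$-adic homological equivalence. The degree of a line bundle depends only on the homology class.
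\end{proof}

Fix a double coset $\mu$, and let $\CY=(g,1)^{-1}(\CT_\mu)\subset\CN$. Let $\Gamma\subset\U(\BV)$ be generated by the elements $(\varpi^a,\varpi^{-a})$ in the split factors $E_j=E_{0,j}\times E_{0,j}$, for a large integer $a$.

\begin{lemma}\label{fix}
The formal scheme $\CY$ is $\pi$-adic, and $\Gamma\backslash\CY$ is quasi-compact. The generic fiber of $\CY$ is reduced of dimension zero. Its $C$-points are the triples $(j,\tau,\Lambda_z)$ for which $g\Lambda_z$ is in position $\mu$ relative to $\Lambda_z$.
\end{lemma}

\begin{proof}
If $\CY\otimes\ov k$ were not a scheme, it would have a $\ov k[[x]]$-point not factoring through $\CN_\red$. The corresponding group $X$ over $\Spec\ov k[[x]]$ has an action of $E$ up to isogeny. Its factor belonging to a field factor $E'$ of $E$ has relative height $[E':F_0]$, so it is isoclinic at both points, with the same slope. Thus $X$ is isoclinic, and hence isogenous to a constant group \cite{OZ}. The framing then extends over $\Spec\ov k[[x]]$, so the point does factor through $\CN_\red$. This contradiction proves the first assertion.

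At a $\ov k$-point of $\CY$, the lattice $\Lambda=\Hom_{O_F}(\Eb_{\ov k},X)$ is a vertex lattice, and $g\Lambda$ is at bounded distance from $\Lambda$. The conjugacy class of $g$ is closed, and $\Gamma$ is cocompact in its centralizer. So there are finitely many such $\Lambda$ modulo $\Gamma$, which gives quasi-compactness.

Both $\CT_\mu^\rig$ and the self-product of $\CN^\rig$ over the period space are \'etale over $\CN^\rig$, so the first is \'etale over the second. Hence $\CY^\rig$ is \'etale over the fixed locus of $g$ in the projective period space. That locus is finite and reduced. The last assertion follows from Proposition~\ref{CM}.
\end{proof}

\begin{lemma}\label{cycle}
The $\Gamma$-equivariant class $\BL(g,1)^*\CO_{\CT_\mu}$, viewed in the Grothendieck group of coherent sheaves on $\Gamma\backslash\CY$, is an integral combination of classes of integral curves and closed points. Each horizontal component of $\Gamma\backslash\CY$ occurs with coefficient one.
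\end{lemma}

\begin{proof}
Let $\mathcal I$ be the ideal of the regular embedding $(g,1)$, whose normal bundle has rank $2m-1$. By the spectral sequence of the $\mathcal I$-adic filtration, our class is the derived restriction of $\mathrm{gr}_{\mathcal I}\CO_{\CT_\mu}$ to the zero section of the normal bundle. This graded module descends to $\Gamma\backslash\CY$, and its support has dimension at most $2m$.

By Lemma~\ref{fix}, the maximal flat closed subscheme of $\Gamma\backslash\CY$ is finite over $O_{\breve F}$, so it is one-dimensional. The graded module has a finite filtration whose quotients live either over this subscheme or over $(\Gamma\backslash\CY)_\red$. A quotient of the second kind is a coherent sheaf of dimension at most $2m$ on a vector bundle of rank $2m-1$ over a scheme of finite type. Pullback to a vector bundle is surjective on Chow groups \cite[Prop.~1.9]{Fu}. So the class of this sheaf is pulled back from a class of dimension at most one. This proves the first assertion. The coefficients of the horizontal components are read off on the generic fiber, where the intersection is transversal by Lemma~\ref{fix}.
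\end{proof}

\begin{proof}[Proof of Theorem~\ref{geomFE}]
We may assume that $f=\mathbf 1_\mu$. Let $u\in\BV^\times$. Only finitely many $\Gamma$-translates of $u$ lie in a given lattice, and $\phi_z(u)$ is finite for all $z\in\CY(O_C)$ by Proposition~\ref{horiz}. So $\CY\cap\CZ(u)$ is quasi-compact with empty generic fiber, and it is therefore a proper scheme.

Closed points have intersection number zero with a divisor. So Lemma~\ref{cycle} gives finitely many curves $\mathcal C_i\subset\CN_\red$ and integers $m_i$, independent of $u$, such that
\[
I(u)=\sum_{\alpha\in\Gamma}\Bigl(\sum_{z\in\Gamma\backslash\CY(O_C)}\phi_z(\alpha u)+\sum_im_i\,\phi_{\mathcal C_i}(\alpha u)\Bigr).
\]
The summands are locally constant on $\BV^\times$ and compactly supported. By \eqref{az}, they have at most logarithmic growth as $u_j\to0$ for non-split $j$. The number of $\alpha$ with $\alpha u$ in a given lattice is bounded by a constant times the product of the factors $1+\bigl|\log|\xi_j(u)|\bigr|$ over the split $j$. Hence $I$ is locally constant on $\BV^\times$, and the series converges locally in $L^1$. We may therefore take Fourier transforms termwise. Propositions~\ref{horiz} and~\ref{vert} give
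\[
I+\wh I=\sum_{z\in\CY(O_C)}a_z .
\]
For each non-split $j$ there are $[E_j:F]$ embeddings $\tau$, and the sum of the functions $\mathbf 1_{\Lambda_z}$ for fixed $(j,\tau)$ is $\Orb(g,\cdot\,;f)$ on $V'_j\oplus\BV^j$. Now compare \eqref{az} with \eqref{defA}.
\end{proof}

\part{Analytic side}

\section{Fourier transforms of orbital integrals}

Let $g\in\U(V)$ be regular. Put $\epsilon_V=1$ if $V$ is split and $\epsilon_V=-1$ otherwise. Fix $\gamma\in S$ with the same characteristic polynomial as $g$, and a cyclic vector $v\in F_0^{2m}$. These identify $F_0^{2m}$ with $E_0$. The triple $(\gamma,v,\tr(\xi\,\cdot))$ matches the pair with invariant $\xi$. Let $O_s(\xi)$ be the value of $O_\varphi(\,\cdot\,;s)$ on this triple, and let $\partial O$ be its derivative at $s=0$.

\begin{proposition}\label{anFE}
The functions $O_0\circ\xi$ and $\partial O\circ\xi$ are locally constant on $V^\times$ and locally integrable on $V$, and $\wh{O_0\circ\xi}=\epsilon_V\,O_0\circ\xi$. If $V$ is non-split and $O_0\circ\xi=0$, then
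\[
\partial O\circ\xi+\wh{\partial O\circ\xi}=-\log q\cdot(\CA O_0)\circ\xi .
\]
\end{proposition}

\begin{proof}
For $a\in E_0^\times$, write $\eta(a)$ and $|a|$ for the values at $\mathrm N_{E_0/F_0}(a)$. Note that $\eta(-1)=1$ in this notation, since $[E_0:F_0]$ is even. The function $h\mapsto\Phi_\varphi(h^{-1}\gamma h)$ has compact support modulo $E_0^\times$. So $O_s$ is a finite combination, with coefficients in $\mathbb C[q^{\pm s}]$, of integrals
\[
\int_{E_0^\times}\mathbf 1_L(a)\,\mathbf 1_{L^\vee}(\xi/a)\,\eta(a)|a|^{-s}\,d^\times a ,
\]
where $L\subset E_0$ is an $O$-lattice. This gives the local constancy. At $s=0$, it also bounds the value and the derivative by powers of logarithms.

The Fourier transform on $E_0$ of the displayed integral is a constant times $\int\mathbf 1_L(a)\mathbf 1_L(ab)\eta(a)|a|^{1-s}d^\times a$. Hence the Fourier transform $O_s^\wedge$ of $O_s$ is even, it is square integrable for small $s$, and
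\[
O_s^\wedge(1/b)=\eta(b)|b|^{1-s}O_s^\wedge(b).
\]
For a Schwartz function $\phi$ on $V$, put $G_\phi(b)=\int\phi(u)\psi((bu,u))\,du$. The Weil index of the form $(bu,u)$ is $\epsilon_V\eta(b)$, so
\[
G_{\wh\phi}(b)=\epsilon_V\,\eta(b)|b|^{-1}G_\phi(-1/b).
\]
The same formula on each factor $V_j$ shows that $G_\phi$ is square integrable. Plancherel's formula on $E_0$ and the substitution $b\mapsto-1/b$ now give
\[
\int_V(O_s\circ\xi)\,\phi=\int_{E_0}O_s^\wedge\,G_\phi\,db,\qquad\int_V(O_s\circ\xi)\,\wh\phi=\epsilon_V\int_{E_0}|b|^{-s}\,O_s^\wedge\,G_\phi\,db .
\]
At $s=0$ this is the first formula.

Differentiating at $s=0$ introduces the multiplier $-\log|b|=-\sum_j\log|b_j|$. Away from $0$, the inverse Fourier transform of $-\log|b_j|$ is the multiplicative Haar measure on $E_{0,j}^\times$ giving the units volume $\log q_j$, where $q_j$ is the order of the residue field. This measure is $[E_j:F]\log q\cdot d'\xi_j/|\xi_j|$. Since $O_0$ vanishes on the open set $\xi(V^\times)$, the multiplier acts there by convolution with these measures. For split $j$, changing $\xi_j$ does not change the hermitian space, so the $j$-th term vanishes. The remaining terms add up to $\log q\cdot\CA O_0$. As $\epsilon_V=-1$, the second formula follows.
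\end{proof}

\section{The transfer of the test functions}

\begin{proposition}\label{FL}
For $\varphi=\mathbf 1_{K'^\flat}$ we have $O_\varphi(g,u;0)=\Orb(g,u;\mathbf 1_{K^\flat})$ for all pairs on both spaces.
\end{proposition}

\begin{proof}
Write $\Phi=\Phi_\varphi$. Since $x_0\ov x_0^{-1}=\gamma_0$, the function $\Phi$ is supported on the elements $\kappa\gamma_0\ov\kappa^{-1}$ with $\kappa\in K'^\flat$. For $h\in J$, the reduction of $x_0hx_0^{-1}$ commutes with that of $\pi\gamma_0$, which is nilpotent with $m$ Jordan blocks of size two. So $\det h$ is a square. As $\det x_0=2^m$, we get $\Phi(\gamma_0)=\wt\eta(\pi)^m$.

For $\gamma\in S$ put $\beta=\gamma+\gamma^{-1}$ and $R=O[\beta,\pi(\gamma-\gamma^{-1})]$. This is a commutative ring of matrices over $F_0$, and it consists of integral matrices exactly when $\pi\gamma$ is integral. That is the case on the support of $\Phi$, where the eigenvalues of $\gamma$ are therefore units.

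Let $D$ be the difference of the two sides. By transvection it suffices to consider regular $g$. The function $\Orb(g,\cdot\,;\mathbf 1_{K^\flat})$ is a sum of characteristic functions of self-dual lattices, which converges locally in $L^1$ as in \S\ref{s:fixed}. So it equals its Fourier transform. By Lemma~\ref{inv} and Proposition~\ref{anFE}, $D$ satisfies (R1)--(R3). By Theorem~\ref{rigid}, it is enough to check that $D(g,u)=0$ when $O_F[g]u$ is a self-dual lattice in $V$.

In this case $\Orb(g,u;\mathbf 1_{K^\flat})=1$. On the other side, $v^*Rv\subset F_0\cap\pi^{-1}O_F=O$. A lattice $L=hO^{2m}$ which contributes to $O_\varphi$ is stable under $R$, contains $v$, and satisfies $v^*L\subset O$. The lattice $Rv$ also has these properties. Let $\beta_1,\dots,\beta_{2m}\in R\otimes O_F$ be the elements $1,\pi\gamma,\beta,\pi\gamma\beta,\dots,\beta^{m-1},\pi\gamma\beta^{m-1}$. Column operations give
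\[
\det(\beta_iv)_i=\pi^m\det(\gamma^iv)_{-m<i\le m},
\]
and similarly for $v^*$. By self-duality, $\det(v^*\beta_i\beta_lv)_{i,l}$ is then a unit. So for every $L$ with the three properties, the $\beta_iv$ form a basis of $L\otimes O_F$, and hence $L=Rv$. Choose coordinates with $Rv=O^{2m}$. Then $\kappa=(\beta_iv)_i$ lies in $K'^\flat$ and satisfies $\gamma\ov\kappa=\kappa\gamma_0$. By \eqref{equiv},
\[
\Phi(\gamma)=\wt\eta(\pi^{m}/\det\kappa)=\omega(\gamma,v)^{-1}.
\]
Thus $O_\varphi(g,u;0)=1$.
\end{proof}

To pass to general $\varphi$ we use the spectral characterization of transfer, which rests on \cite{BP2}. Let $J_\varrho$ be the relative character of a tempered representation $\varrho$ of $G_i$ which is distinguished by $\U(W_i^\flat)$. Let $I_\Pi$ be the Jacquet--Rallis relative character of its base change $\Pi$. These distributions depend linearly on the operator by which the test function acts in the representation (or in its contragredient, according to convention).

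\begin{theorem}[{\cite[\S4]{BLZZ}}]\label{spectral}
There are non-zero constants $c_0,c_1$ such that $f'$ transfers to $(f_0,f_1)$ if and only if $I_\Pi(f')=c_iJ_\varrho(f_i)$ for $i=0,1$ and all such $\varrho$.
\end{theorem}

The transfer factor of \cite{BLZZ} differs from ours by a constant on each of the two sets of orbits. These constants are absorbed in $c_0$ and $c_1$.

\begin{proof}[Proof of Theorem~\ref{main}(i)]
For the unit element $\varphi=\mathbf 1$, apply Proposition~\ref{FL} and Lemma~\ref{cayley}. In general, $f'_{\mathbf 1}$ is left $K'^\flat$-invariant, and $f'_\varphi$ is its left convolution by $\varphi$. So $I_\Pi(f'_\varphi)$ is a multiple of $I_\Pi(f'_{\mathbf 1})$.

Suppose that $\varrho=\varrho_1\otimes\varrho_2$ is a representation of $G_0$ and that $\varrho_1$ is $K^\flat$-spherical, with parameter $(\chi_i)$. Then $\Pi_1$ is unramified with parameter $(\chi_i^{\pm1})$. Passing from $\mathbf 1$ to $\varphi$ thus multiplies $I_\Pi$ and $J_\varrho$ by the same value of the Satake transform. For all other $\varrho$, on $G_0$ or on $G_1$, the unitary side vanishes for every $\varphi$. Then $I_\Pi(f'_{\mathbf 1})=0$, and so $I_\Pi(f'_\varphi)=0$. Now apply Theorem~\ref{spectral}.
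\end{proof}

\begin{proof}[Proof of Proposition~\ref{prou}]
Let $f'$ be such a function. Average it on the right over the diagonal torus of $\GL_{2m}(O)$ against $\eta\circ\det$. This does not change its orbital integrals. Since $F$ and $F_0$ have the same residue field, the result transforms under the Iwahori subgroup of $\GL_{2m}(F)$ by the non-trivial character $\wt\eta\circ\det$. It therefore acts by zero whenever $\Pi_1$ is unramified. By Theorem~\ref{spectral}, $J_\varrho(\mathbf 1_{K^\flat\times K})=0$ whenever $\varrho_1$ is spherical, and hence for all $\varrho$. So all orbital integrals of $\mathbf 1_{K^\flat\times K}$ vanish, which is absurd.
\end{proof}

\section{Comparison}

\begin{proof}[Proof of Theorem~\ref{main}(ii)]
By part (i) and Lemma~\ref{cayley}, we have $O_\varphi(g,u;0)=\Orb(g,u;f)$ for all pairs. In particular this value vanishes on $\BV$. So for pairs on $\BV$, the quantity
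\[
D(g,u)=2\,\frac d{ds}\Big|_{s=0}O_\varphi(g,u;s)+\Int(g,u;f)\cdot\log q
\]
does not depend on the choice of triple. By Lemma~\ref{inv} and \eqref{geominv}, it vanishes unless $(u,u)\in O$ and is invariant under transvections. This gives (R2). For regular $g$, Proposition~\ref{anFE} and Theorem~\ref{geomFE} give
\[
D+\wh D=-2\log q\cdot(\CA O_0)\circ\xi+2\log q\cdot(\CA O_0)\circ\xi=0,
\]
which is (R1). Condition (R3) holds because $\Phi_\varphi$ has compact support, and because a fixed multiple $\pi^ag$ preserves a lattice whenever $\Int(g,u;f)\ne0$.

By Theorem~\ref{rigid}, $D$ vanishes for regular $g$, and by transvection it vanishes for all pairs. Lemma~\ref{cayley} now gives the identity. Properness was shown in \S\ref{s:fixed}.
\end{proof}

\part{Rigidity}

\section{An uncertainty principle}

By the \emph{support} of a function on $V^\times$ we mean the set where it is non-zero. Let $g$ be regular, and let $V=V'\oplus V''$ correspond to a decomposition $E_0=E_0'\times E_0''$.

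\begin{lemma}\label{unc}
Let $\phi$ be locally constant on $V^\times$ and locally integrable on $V$. Assume that $\phi$ is fixed by $\SL_2(R)$ for an order $R\subset E'_0$.
\begin{enumerate}
\item[(a)] Let $u$ be in the support of $\phi$, and let $x\in E'_0$ be non-integral over $O$. Then the support contains points $y$ with $(xy',y')\notin O$ and with $y''$ arbitrarily close to $u''$.
\item[(b)] If $E'_0$ is a field of odd ramification index over $F_0$ and $R$ is its maximal order, then $\phi=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Multiply $\phi$ by the characteristic function of a small compact open neighborhood of $u''$. If the claim fails, the resulting function is fixed by $n(x)$, and hence by $h=n(x)n^-(1)$. The trace of $h$ is $2+x$, so $h$ is hyperbolic in some factor $\SL_2(E_{0,j})$. The conjugates of an open subgroup of this factor by the powers of $h$ contain two opposite unipotent subgroups, so they generate the factor. Thus the function is fixed by $n(E_{0,j})$. It then vanishes on $V^\times$, a contradiction.

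(b) Here $E'_0\otimes F$ is a ramified quadratic extension of $E'_0$. The vectors $y\in V'$ with $(Ry,y)\subset O$ form a lattice $\Lambda$, and $\Lambda\subsetneq\Lambda^\vee$. In the variable $y'$, both $\phi$ and its Fourier transform are supported on $\Lambda$. So $\phi$ is also invariant under $\Lambda^\vee$, and it vanishes.
\end{proof}

\section{Proof of Theorem~\ref{rigid}}

Assume that $D\neq0$. We will choose transvection parameters $\nu$ subject to congruence conditions only, so we can always keep $g$ regular.

\subsection{Pairs of maximal height}
Let $\|\cdot\|$ be the Gauss norm. Let $\CS$ be the set of pairs in the support of $D$ for which $\|P\|$ is maximal. It is non-empty by (R3). By (R2) and \eqref{pencil}, applied with a unit $\nu$, we have $\|Q\|\le\|P\|$ on $\CS$. We scale $P$ and $Q$ by a common factor making $P$ primitive, and write $\ov P,\ov Q$ for their reductions.

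Let $\fp\subset\ov k^\times$ be an orbit under Galois conjugation and inversion. Let $V_\fp$ be the orthogonal summand of $V_c$ on which the eigenvalues of $g$ reduce into $\fp$. The polar part of $M$ at these eigenvalues is $\sum_{i\geq1}\pi(g^iu_\fp,u_\fp)\,t^{-i}$. Since $\|M\|\le1$, Hensel's lemma and partial fractions show that this polar part is integral. So on $\CS$ we have
\begin{equation}\label{mom}
(O_F[g]u_\fp,u_\fp)\subset\pi^{-1}O_F .
\end{equation}
Let $R_\fp$ be the ring of self-adjoint elements of $O_F[g|V_\fp]$. If $(g,u)\in\CS$, then the whole support of $D(g,\cdot)$ lies in $\CS$. By \eqref{mom}, $D(g,\cdot)$ is fixed by $n(R_\fp)$. By (R1) it is also fixed by $n^-(R_\fp)$. As $R_\fp$ is semi-local, we conclude that
\begin{equation}\label{SL2R}
D(g,\cdot)\text{ is fixed by }\SL_2(R_\fp).
\end{equation}

Define
\[
\delta_\fp=\sum_{a\in\fp}\min(\ord_a\ov P,\ord_a\ov Q).
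\]
This is the corank of the reduction of the form $\pi(\ ,\ )$ on $O_F[g]u_\fp$. For fixed $g$ it depends only on $u_\fp$, and it is locally constant. It is zero exactly when $O_F[g]u_\fp$ is self-dual. It equals $\dim V_\fp$ exactly when $(O_F[g]u_\fp,u_\fp)\subset O_F$. We must show that $\sum_\fp\delta_\fp$ takes the value zero on $\CS$.

Suppose not. Take a pair in $\CS$ minimizing this sum, and fix $\fp$ with $d:=\delta_\fp>0$. Let $\CS_1$ be the set of minimizing pairs with $\dim V_\fp=\delta_\fp=d$. By \eqref{pencil}, for all $\nu$ outside at most one residue class, transvection by $\nu$ takes our pair into $\CS_1$. We call such $\nu$ \emph{good}. In particular $\CS_1$ is non-empty.

\subsection{The eigenvalues are close to $\pm1$}
Let $(g,u)\in\CS_1$, and write $V=V'\oplus V''$ with $V'=V_\fp$. Let $D'$ be the product of $D(g,\cdot)$ with the characteristic function of a small compact open neighborhood of $u''$. On the support of $D'$, the $\delta_{\fp'}$ with $\fp'\neq\fp$ are constant, and $\delta_\fp\le d$. By minimality, this support lies in $\CS_1$. So its points $y$ satisfy $(O_F[g]y',y')\subset O_F$, and hence
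\[
\bigl(\pi^{-1}(g-g^{-1})y',y'\bigr)\in O .
\]
By \eqref{SL2R} and Lemma~\ref{unc}(a), the self-adjoint operator $\pi^{-1}(g-g^{-1})$ on $V'$ is integral over $O$. It follows that $\fp=\{\varepsilon\}$ with $\varepsilon=\pm1$, and that on $V'$
\[
g=\varepsilon\,\frac{1+\pi x}{1-\pi x}
\]
with $x$ self-adjoint and integral over $O$. This holds at every point of $\CS_1$.

Use the coordinate $s$ given by $t=\varepsilon(1+\pi s)/(1-\pi s)$, in which $M\in F_0(s)$. Let $A\in O[s]$ be the characteristic polynomial of $x$. The contribution of $u'$ to $M$ is $\frac12((1-\varpi sx)(s-x)^{-1}u',u')$. So
\[
M=\frac BA+h,\qquad\frac BA=\tfrac12\bigl((1-\varpi x^2)(s-x)^{-1}u',u'\bigr),
\]
with $\deg B<d$. Here $h$ is the sum of the contribution of $u''$ and the constant $-\frac12\varpi(xu',u')\in\varpi O$. The contribution of $u''$ is regular and bounded by $1$ on the whole residue disc of $\varepsilon$. So $h$ lies in the ring $O\langle s\rangle$ of restricted power series, and its reduction is a constant $\ov h\in k$ depending only on $g$ and $u''$. A parameter $\nu$ is good exactly when $\ov\nu\ov h\ne1$.

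After transvection by a good $\nu$ we are again in $\CS_1$. By \eqref{pencil}, the function
\begin{equation}\label{newA}
(1-\nu h)A-\nu B
\end{equation}
therefore has $d$ zeros in the disc $|s|\le1$, and these are the roots of the new $A$. Taking for $\nu$ a good unit shows that $B\in O[s]$, since otherwise \eqref{newA} would have at most $\deg B<d$ such zeros. Transvection by a good $\nu$ thus has the effect
\begin{equation}\label{pencil2}
(\ov A,\ov B)\longmapsto(\ov A-\nu'\ov B,\ \text{unit}\cdot\ov B),\qquad\nu'=\ov\nu/(1-\ov\nu\ov h).
\end{equation}
Here $\nu'$ takes at least $q-1\geq2$ values.

The integrality of $B$ says that $(O[x]u',u')\subset O$. This holds on the whole support of $D'$, so $D'$ is fixed by $n(O[x])$. By \eqref{SL2R} it is also fixed by the Weyl element of $\SL_2(R_\fp)$. Hence
\begin{equation}\label{SL2x}
D'\text{ is fixed by }\SL_2(O[x]).
\end{equation}

\subsection{Removing common factors}
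Choose a point of $\CS_1$ at which $\gcd(\ov A,\ov B)$ has minimal degree. We claim that this degree is zero. Otherwise, let $\fq$ be an irreducible common factor. By \eqref{pencil2}, a transvection arranges that $\ord_\fq\ov A\le\ord_\fq\ov B$ without changing the gcd.

Let $e_\fq\in O[x]$ be the idempotent belonging to $\fq$. The inequality just arranged says that $(O[x]e_\fq u,u)\subset\varpi O$. By \eqref{SL2x}, Lemma~\ref{unc}(a) applies to $D'$, the summand $e_\fq V'$ and the element $\varpi^{-1}e_\fq$. It gives a point $y$ of the support for which $(e_\fq y,y)$ is a unit and whose other components are close to those of $u$. At $(g,y)\in\CS_1$, the multiplicity of $\fq$ in the gcd is smaller and the other multiplicities are unchanged. This contradicts minimality.

So the set $\CS_2\subset\CS_1$ on which $\ov A$ and $\ov B$ are coprime is non-empty. It is stable under good transvections.

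\subsection{Counting squares}
We claim that $\ov A$ is a square at every point of $\CS_2$. Let $\fq$ be an irreducible factor of $\ov A$, and let $\mathfrak m$ be the corresponding maximal ideal of $O\langle s\rangle$. Then $B+hA\notin\mathfrak m$. If $A\in\mathfrak m^2$, we apply a transvection with $\nu\in\varpi O^\times$. By \eqref{newA}, this achieves $A\notin\mathfrak m^2$ and does not change $\ov A$. The factor of $O[x]$ at $\fq$ is then a discrete valuation ring, with ramification index $\ord_\fq\ov A$. By \eqref{SL2x} and Lemma~\ref{unc}(b), this index is even. The claim follows.

Fix $(g,u)\in\CS_2$ and a non-zero value $\nu'$ in \eqref{pencil2}. By \eqref{SL2x}, the pair $(g,au'+u'')$ lies in $\CS_2$ for every $a\in O[x]^\times$. It has the same $\ov A$ and $\ov h$ as $(g,u)$, and $\ov B$ is replaced by the remainder $\ov B_a$ of $a^2\ov B$ modulo $\ov A$. By the claim, all the polynomials $\ov A-\nu'\ov B_a$ are monic squares of degree $d$, and none of them equals $\ov A$. There are only $q^{d/2}-1$ such squares.

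On the other hand, the number of distinct $\ov B_a$ is the number of squares in $(k[s]/\ov A)^\times$. Write $\ov A=\prod\fq^{2m_\fq}$ and $q_\fq=q^{\deg\fq}$. Since $q\geq3$, this number is
\[
\prod_\fq\tfrac12(q_\fq-1)\,q_\fq^{2m_\fq-1}\ \geq\ \prod_\fq q_\fq^{m_\fq}=q^{d/2}.
\]
This contradiction completes the proof of Theorem~\ref{rigid}.\qed

\begin{thebibliography}{BLZZ}

\bibitem[ACZ]{ACZ} T.~Ahsendorf, C.~Cheng, T.~Zink, \emph{$\mathcal O$-displays and $\pi$-divisible formal $\mathcal O$-modules}, J. Algebra \textbf{457} (2016).

\bibitem[Ar]{Ar} M.~Artin, \emph{Supersingular K3 surfaces}, Ann. Sci. \'Ecole Norm. Sup. \textbf{7} (1974).

\bibitem[BP1]{BP1} R.~Beuzart-Plessis, \emph{A new proof of the Jacquet--Rallis fundamental lemma}, Duke Math. J. \textbf{170} (2021).

\bibitem[BP2]{BP2} R.~Beuzart-Plessis, \emph{Plancherel formula for $\GL_n(F)\backslash\GL_n(E)$ and applications to the Ichino--Ikeda and formal degree conjectures for unitary groups}, Invent. Math. \textbf{225} (2021).

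\bibitem[BLZZ]{BLZZ} R.~Beuzart-Plessis, Y.~Liu, W.~Zhang, X.~Zhu, \emph{Isolation of the cuspidal spectrum, with applications to the Gan--Gross--Prasad conjecture}, Ann. of Math. \textbf{194} (2021).

\bibitem[Fa]{Fa} L.~Fargues, \emph{Groupes analytiques rigides $p$-divisibles}, Math. Ann. \textbf{374} (2019).

\bibitem[FF]{FF} L.~Fargues, J.-M.~Fontaine, \emph{Courbes et fibr\'es vectoriels en th\'eorie de Hodge $p$-adique}, Ast\'erisque \textbf{406} (2018).

\bibitem[Fu]{Fu} W.~Fulton, \emph{Intersection theory}, 2nd ed., Springer, 1998.

\bibitem[GGP]{GGP} W.~T.~Gan, B.~Gross, D.~Prasad, \emph{Symplectic local root numbers, central critical $L$-values, and restriction problems in the representation theory of classical groups}, Ast\'erisque \textbf{346} (2012).

\bibitem[Le]{Le} S.~Leslie, \emph{The endoscopic fundamental lemma for unitary Friedberg--Jacquet periods}, arXiv:1911.07907.

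\bibitem[LL]{LL} C.~Li, Y.~Liu, \emph{Chow groups and $L$-derivatives of automorphic motives for unitary groups, II}, Forum Math. Pi \textbf{10} (2022).

\bibitem[LRZ]{LRZ} C.~Li, M.~Rapoport, W.~Zhang, \emph{Arithmetic fundamental lemma for the spherical Hecke algebra}, arXiv:2305.14465.

\bibitem[LZ]{LZ} C.~Li, W.~Zhang, \emph{Kudla--Rapoport cycles and derivatives of local densities}, J. Amer. Math. Soc. \textbf{35} (2022).

\bibitem[LuRZ]{LuRZ} Y.~Luo, M.~Rapoport, W.~Zhang, \emph{More regular formal moduli spaces and arithmetic transfer conjectures: the ramified quadratic case}, arXiv:2507.01395.

\bibitem[MZ]{MZ} A.~Mihatsch, W.~Zhang, \emph{On the arithmetic fundamental lemma conjecture over a general $p$-adic field}, J. Eur. Math. Soc. \textbf{26} (2024).

\bibitem[OZ]{OZ} F.~Oort, T.~Zink, \emph{Families of $p$-divisible groups with constant Newton polygon}, Doc. Math. \textbf{7} (2002).

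\bibitem[RSZ1]{RSZ1} M.~Rapoport, B.~Smithling, W.~Zhang, \emph{On the arithmetic transfer conjecture for exotic smooth formal moduli spaces}, Duke Math. J. \textbf{166} (2017); arXiv:1503.06520.

\bibitem[RSZ2]{RSZ2} M.~Rapoport, B.~Smithling, W.~Zhang, \emph{Regular formal moduli spaces and arithmetic transfer conjectures}, Math. Ann. \textbf{370} (2018).

\bibitem[RZ]{RZ} M.~Rapoport, T.~Zink, \emph{Period spaces for $p$-divisible groups}, Ann. of Math. Stud. \textbf{141}, Princeton, 1996.

\bibitem[SW]{SW} P.~Scholze, J.~Weinstein, \emph{Moduli of $p$-divisible groups}, Camb. J. Math. \textbf{1} (2013).

\bibitem[Z12]{Z12} W.~Zhang, \emph{On arithmetic fundamental lemmas}, Invent. Math. \textbf{188} (2012).

\bibitem[Z21]{Z21} W.~Zhang, \emph{Weil representation and arithmetic fundamental lemma}, Ann. of Math. \textbf{193} (2021).

\bibitem[ZZ]{ZZ} Z.~Zhang, \emph{Maximal parahoric arithmetic transfers, resolutions and modularity}, arXiv:2112.11994.

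\end{thebibliography}

\end{document}
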